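# Computing degrees of secant varieties of threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula for the degrees of all secant varieties of a smooth complex projective threefold embedded by a sufficiently ample line bundle. More generally, we evaluate the top Segre classes of tautological line bundles on the smoothable component of the Hilbert scheme of points of any such threefold. For surfaces this evaluation is Lehn's formula. In dimension three the generating function comes from a Cauchy-type determinant and a power of the MacMahon function.

## 1. Introduction

**1.1.** Let $X$ be a smooth complex projective threefold and $L$ a line bundle on $X$. Let $H_k(X)$ be the closure of the set of reduced subschemes in the Hilbert scheme of $k$ points, and $L^{[k]}$ the tautological bundle. We compute the Segre numbers
$$s_k(X,L)=\int_{H_k(X)}c(L^{[k]\vee})^{-1}$$
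for every $k$, $X$ and $L$. Let $\sigma_k(X)$ be the variety swept out by the $k$-secant $(k-1)$-planes. If $L$ separates subschemes of length $k$, then $s_k$ is $\deg\sigma_k(X)$ times the number of these planes through a general point of $\sigma_k(X)$, and is $0$ if that number is infinite. If $L$ separates subschemes of length $2k$, then $s_k=\deg\sigma_k(X)$.

Aluffi [1] reduced the computation of Segre classes in projective space to elimination, with enumerative geometry among the intended applications. Secant degrees are a basic problem of this kind (Example 6.2), but elimination treats only one small case at a time. For surfaces the general answer was conjectured by Lehn [14] and proved by Voisin [23] and Marian, Oprea and Pandharipande [15]. Those proofs use the smoothness of the Hilbert scheme. For threefolds smoothness fails once $k\ge4$, and the explicit general formulas we know of stop at $k=3$; see [6]. Rennemo [20] proved, nonconstructively, that $s_k$ is a universal polynomial in Chern numbers. Bérczi [3] has proposed a residue formula in all dimensions. It involves multidegrees of Borel orbit closures for which no general formula is known, and we do not use it.

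**1.2.** Our proof avoids the singularities of $H_k(X)$. A general point of $\sigma_k(X)$ comes from a Gorenstein scheme with a generator of its dualizing module. Locally, this is a triple of commuting *symmetric* matrices with a cyclic vector; compare Jelisiejew [11]. Adding a fourth matrix gives a complex, of the type introduced by Polishchuk and Vaintrob [18], whose Euler characteristic contains $s_k$. We determine it by a wall-crossing formula and a residue calculation.

Several ideas are borrowed. The matrix model is an orthogonal version of Nekrasov's [16], and appears in the physics of D-instantons [4, 10]. The wall-crossing argument adapts the localization of Teleman and Woodward [22]; see also [9]. Lemma 3.3 is a variant of Okounkov's factorization lemma [17, §5.3]. Lemma 5.2 extends the Zamolodchikov–Poghossian recursion for instanton sums [19] to arbitrary tautological insertions. We solve it with the usual determinant for KP solitons [21].

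**1.3.** The formula is stated in §2, where we deduce it from two identities for a local series. In §3 we express that series through symmetric matrices. The identities are proved in §§4 and 5, and §6 contains examples. We do not treat dimension four or more, nor the excess terms needed to obtain $\deg\sigma_k(X)$ when $L$ does not separate $k$ points.

## 2. The formula

**2.1.** Let $a,b,\ell,z$ be variables. For $r,s\ge1$ put
$$\Pi_{rs}=\prod_{\substack{-r<i\le r,\ -s<j\le s\\ (i,j)\ne(0,0),(r,s)}}(ia+jb),\qquad
U_{rs}=\prod_{i=1}^r\frac{\ell+(2i-r-1)a-(s+1)b}{\ell+(2i-r-1)a+(s-1)b}.$$
Consider the determinant
$$\Delta(U)=\det\left(\delta_{(r',s'),(r,s)}+\frac{2(-z)^{rs}\,U_{rs}}{\Pi_{rs}\,\big[(r'a-s'b)^2-(ra+sb)^2\big]}\right),$$
with rows and columns indexed by pairs of positive integers. Modulo $z^{k+1}$ only the pairs with $rs\le k$ matter. Let $\Delta(1)$ be the same determinant with every $U_{rs}$ replaced by $1$, and set
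$$\mathcal E=-a^2b\,\log\frac{\Delta(U)}{\Delta(1)},\qquad M(q)=\prod_{n\ge1}(1-q^n)^{-n}.$$

**Theorem 2.1.** *Each coefficient of $\mathcal E$ in $z$, expanded at $\ell=\infty$, is a power series in $c_1=b$ and $c_2=-a^2$. Write $\mathcal E=\mathcal E(c_1,c_2,\ell)$ and*
$$q=z^2\exp\big(8\,\partial_\ell^3\mathcal E(0,0,1)\big)=z^2-48z^3+1992z^4-\cdots.$$
*For every smooth complex projective threefold $X$, with Chern classes $c_i$, and every line bundle $L$,*
$$\sum_{k\ge0}s_k(X,L)\,z^k=M(q)^{\frac12\int_X(c_3-c_1c_2)}\ \exp\int_X\mathcal E\big(c_1,c_2,1-c_1(L)\big).$$

**2.2.** Let a torus act on $\mathbb A^3$ with tangent weights $\epsilon_1,\epsilon_2,\epsilon_3$. Let $Y_k$ be the total space of $\mathcal O^{[k]\vee}$ over $H_k(\mathbb A^3)$, with an extra weight $\ell$ on the fibres. Its points are pairs $(\xi,\lambda)$ with $\lambda\in\mathcal O_\xi^\vee$. The functions $\operatorname{tr}(x^n|\mathcal O_\xi)$ and $\lambda(x^n)$, for $n\in\mathbb N^3$, define a proper birational map onto an affine variety $\overline Y_k$.

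Write $\operatorname{vol}$ for the equivariant multiplicity at the origin [5], and define
$$Z(\ell)=\sum_kz^k\operatorname{vol}(\overline Y_k)=\sum_kz^k\int_{H_k(\mathbb A^3)}\frac1{e(\mathcal O^{[k]\vee}\otimes\ell)}.$$
The coefficient of $z^k$ is symmetric in the $\epsilon_i$ and homogeneous of degree $-4k$. Its denominator is a product of factors $\epsilon_i$ and $\ell+n\cdot\epsilon$.

**Proposition 2.2.** *Expanded at $\ell=\infty$, the series $G=\epsilon_1\epsilon_2\epsilon_3\log Z$ is a power series in the elementary symmetric functions $c_1,c_2,c_3$ of the $\epsilon_i$. Moreover*
$$\log\sum_k s_k(X,L)z^k=\int_XG\big(c_1,c_2,c_3,1-c_1(L)\big).$$

*Proof.* Let $E(\epsilon_3,\ell)=\sum_{j\le m}\epsilon_3^{-j}E_j(\ell)$, with $E_m\ne0$, be a coefficient of $\log Z$. The variety $H_k(\mathbb A^2\times\mathbb P^1)$ is proper over $\operatorname{Sym}^k\mathbb A^2$. Localization with the line bundle $\mathcal O(n)$ therefore shows that $E(\epsilon_3,\ell)+E(-\epsilon_3,\ell+n\epsilon_3)$ is regular at $\epsilon_3=0$ for all $n$.

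If $m>0$ is even, this gives $E_m=0$. If $m\ge3$ is odd, it gives $2E_{m-1}=nE_m'$ for all $n$; then $E_m$ is constant, hence zero because it vanishes at $\ell=\infty$. So $m\le1$, and the first claim follows by symmetry.

For toric $X$ the second claim is the localization formula. In general, the coefficients of the left side are universal *linear* combinations of the Chern numbers of $(X,L)$. This follows from the proof of [20, Theorem 1.1]: for a multiplicative class, the degree of the class called $D$ there is $k!$ times the coefficient of $z^k$ in the logarithm. Products of projective spaces with line bundles span the space of Chern numbers [13], so the toric case suffices. ∎

**2.3.** We now state the two identities, which are proved in §5 and §4 respectively.

**Proposition 2.3.** *If $(\epsilon_1,\epsilon_2,\epsilon_3)=(a,b,-a)$, then $Z(\ell)=\Delta(U)/\Delta(1)$.*

**Proposition 2.4.** *If $\epsilon_1+\epsilon_2+\epsilon_3=0$, then*
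$$Z(\ell)Z(-\ell)=\sum_\pi\prod_{n\in\pi}\hat q(\ell+2n\cdot\epsilon),$$
*where $\pi\subset\mathbb N^3$ runs over plane partitions and*
$$\hat q(\ell)=\frac{z^2}{\ell^2\prod_i(\ell^2-\epsilon_i^2)}\prod_{I\subset\{1,2,3\}}Z\Big(-\ell+2\sum_{i\in I}\epsilon_i\Big)^{-(-1)^{|I|}}.$$

*Proof of Theorem 2.1.* The substitution $(a,b,-a)$ gives $c_1=b$, $c_2=-a^2$, $c_3=c_1c_2$. By Proposition 2.3, $\mathcal E$ is the restriction of $G$ to $c_3=c_1c_2$. Hence, up to terms of degree at least $4$ in $\epsilon$,
$$G=\mathcal E(c_1,c_2,\ell)+(c_3-c_1c_2)\,G_3(\ell)$$
for some series $G_3$.

To find $G_3$, set $c_1=0$ and write $G=G_0+c_2G_2+c_3G_3+\cdots$. By homogeneity, $G_0$ and $G_2$ are odd in $\ell$ and $G_3$ is even. As $\epsilon\to0$ along a general line, $\log Z(\ell)+\log Z(-\ell)$ tends to $2G_3(\ell)$, and $\hat q(\ell)$ tends to $z^2\ell^{-8}\exp(8G_0'''(\ell))$. Since $M$ counts plane partitions, Proposition 2.4 gives $2G_3(1)=\log M(q)$. Now apply Proposition 2.2. ∎

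**2.4.** Thus $s_k(X,L)$ is obtained in four steps:

- form the two finite determinants indexed by the pairs with $rs\le k$;
- expand $\mathcal E$ through order $z^k$ and degree $3$ in $a,b$;
- read off $q$ from the terms of degree $0$;
- substitute the seven Chern numbers of $(X,L)$.

## 3. Commuting symmetric matrices

**3.1.** Complexes are $\mathbb Z/2$-graded and equivariant for a torus, and weights are those of functions. For a virtual character $W=\sum n_ww$ put $S(W)=\prod(1-w)^{-n_w}$. When the weights involve formal variables, we also read $S(W)$ as the symmetric algebra of a super vector space.

Let $\mathcal M$ be a complex on an affine variety with coherent cohomology, and $o$ an isolated fixed point of its support. Choose eigenfunctions of nontrivial weights $w_i$ that cut out $o$ in the support near $o$. Define $\chi(\mathcal M)$ as $S(\sum w_i)$ times the supercharacter of their Koszul cohomology at $o$. Adding one more eigenfunction changes nothing, so this is well defined. We use three standard properties.

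- (χ1) It is additive, and commutes with restriction to a subtorus for which $o$ remains isolated.
- (χ2) It is constant in a flat family over $\mathbb A^1$, along a section that is a connected component of the fixed locus of the support. Indeed, the Koszul cohomology is then finite over the base.
- (χ3) Suppose the support has dimension $\le n$, and write the weights as $e^{-\beta\epsilon}$. Then $\chi(\mathcal M)=\beta^{-n}\sum m_Y\operatorname{vol}(Y)+O(\beta^{1-n})$, where $\sum m_Y[Y]$ is the $n$-cycle of the cohomology, counted with signs.

**3.2.** Let $f$ and $g$ be maps from a smooth variety to a vector space $F$ and to its dual, with $\sum f^ig_i=0$. Let $\mathcal C(f,g)$ be the complex $\mathcal O\otimes\Lambda[\theta^i]$ with differential
$$d=\sum f^i\,\partial/\partial\theta^i+\sum g_i\,\theta^i.$$
The odd variable $\theta^i$ has the weight of $f^i$. Multiplication by any $f^i$ or $g_i$ is null-homotopic.

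**Lemma 3.1.** *Suppose that at a zero of $(f,g)$ the differential of $(f,g)$ has rank $\dim F$. Then nearby the zero scheme is smooth and the cohomology is a line bundle on it. Its fibre is $\det(\operatorname{coker}df)^\vee$, in parity $\dim\operatorname{coker}df$.*

*Proof.* The image of the differential is maximal isotropic in $F\oplus F^\vee$, so it meets $F^\vee$ in the annihilator of $\operatorname{im}df$. Exchanging $\theta^i$ and $\partial/\partial\theta^i$ along $\operatorname{coker}df$ produces the stated twist and reduces us to surjective $df$. Then $g=Bf$ with $B$ skew, and $\exp(\pm\frac12\sum B_{ij}\theta^i\theta^j)$ conjugates $d$ to the Koszul differential of $f$. ∎

**3.3.** Let $T=\{t_1t_2t_3t_4=1\}$; we adjoin square roots of the $t_i$ when needed. Let $K=\mathbb C^k$ with its standard quadratic form. Take symmetric matrices $A_1,A_2,A_3,\Phi$, with entries of weights $t_1,\dots,t_4$, and vectors $v_1,\dots,v_m\in K$, with entries of weights $y_1,\dots,y_m$. Define $\mathcal C^m_k=\mathcal C(f,g)$ by
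$$f=\big([\Phi,A_1],[\Phi,A_2],[\Phi,A_3];\ \Phi v_j\big),\qquad g=\big([A_2,A_3],[A_3,A_1],[A_1,A_2];\ 0\big).$$
Skew matrices are paired by the trace, and $\sum f^ig_i=0$ is the Jacobi identity.

The ring of $O(k)$-invariants is generated by traces of words in the matrices and by the functions $v_i^{\mathsf T}(\text{word})\,v_j$ [8]. Every point of the quotient of the zero locus is represented by an orthogonal sum
$$K=K'\perp K'',\tag{1}$$
where the $v_j$ generate $K'$ and the four matrices are diagonal on $K''$. Indeed, if the subspace generated by the $v_j$ has a radical, the associated one-parameter subgroup degenerates the point to one where this subspace is smaller. Once it is nondegenerate, the commuting matrices on its complement may be replaced by their joint spectrum. Note that $\Phi=0$ on $K'$.

In particular the invariants of $\mathcal C_k^0$ have cohomology supported on $\operatorname{Sym}^k\mathbb A^4$. For a virtual representation $V$ of $O(k)$ put
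$$\langle V\rangle_k=\chi\big((\mathcal C^0_k\otimes V)^{O(k)}\big),\qquad\langle V\rangle=\sum_kz^k\langle V\rangle_k.$$
Let $W$ be a virtual character whose weights have positive degree in some formal variables. Then $\langle S(WK)\rangle_k$ is the $\chi$ of a complex with extra even and odd vector variables. So it is the expansion of a rational function, with denominators $1-t_i^n$ and $1-ww't^n$ for $w,w'$ in $W$. Filtering by the odd vector variables gives
$$\chi\big((\mathcal C^m_k\otimes V)^{O(k)}\big)=\big\langle V\cdot S\big((1-t_4)\textstyle\sum_j y_jK\big)\big\rangle_k.$$
For this function the denominators involving $y$ are $1-y_iy_jt^n$ with $n\in\mathbb N^3$, because $\Phi=0$ on $K'$.

**3.4.** By *the limit* we mean the substitution
$$t_i=e^{-\beta\epsilon_i},\qquad y=e^{-\beta\ell/2},\qquad z\mapsto\beta^4z,$$
followed by $\beta\to0$ in each coefficient of $z$. All poles lie on translates of subtori. So the limit commutes with restriction to a subtorus along which the function is generically regular.

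**Proposition 3.2.** *In the limit, $\langle1\rangle\to\exp(z/\epsilon_1\epsilon_2\epsilon_3\epsilon_4)$ and $\langle S((1-t_4)yK)\rangle/\langle1\rangle\to Z(\ell)$.*

*Proof.* Take $m=1$. In (1) we have $K'=\mathcal O_\xi$ with a nondegenerate form $\lambda(uu')$, so $\xi\subset\mathbb A^3$ is Gorenstein. Zero-dimensional Gorenstein subschemes of $\mathbb A^3$ are smoothable [12]. Hence the support lies in the union of the images of $\overline Y_j\times\operatorname{Sym}^{k-j}\mathbb A^4$ for $0\le j\le k$. These have dimension $4k$, and the maps onto them are finite and birational.

At a general point of the $j$-th image, $\xi$ is reduced and $\Phi$ has distinct nonzero eigenvalues on $K''$. So $df$ is surjective outside the $K'$-block. On that block it is $\delta\Phi\mapsto([\delta\Phi,A_i],\delta\Phi\,v)$, which is injective because $v$ is cyclic. Thus $\dim\operatorname{coker}df=j(j-1)$.

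The variations of $A_2,A_3$ on $K'$ lie in $\ker df$. They contribute $j(j-1)$ to the rank of $dg$, since $A_1$ has distinct eigenvalues. So Lemma 3.1 applies. The cohomology is a line of even parity, on which the stabilizer $\{\pm1\}^{k-j}$ acts trivially. Every component therefore has multiplicity $1$.

The case $m=0$ is the same argument with $j=0$. Now apply (χ3). ∎

**3.5.** The next lemma is used only for Proposition 2.4.

**Lemma 3.3.** *The coefficients of $\log\langle S(WK)\rangle$ have at most a simple pole along $t_4=1$.*

*Proof.* Let $\mathcal F_k$ be the cohomology of $(\mathcal C_k^0\otimes S(WK))^{O(k)}$. Through the spectrum of $\Phi$ it is a module over $\operatorname{Sym}^k\mathbb A^1$. Restriction to block-diagonal data gives coassociative maps
$$\delta:\mathcal F_{i+j}\to\mathcal F_i\otimes\mathcal F_j.$$

These become isomorphisms after the étale base change to pairs $(\sigma,\sigma')$ of disjoint spectra. Indeed, there we may take $\Phi$ block-diagonal and reduce the group to $O(i)\times O(j)$. The off-diagonal entries $f^a$ of the $[\Phi,A_i]$ are then coordinates on the off-diagonal blocks of the $A_i$. The kernel of the restriction is the ideal generated by these $f^a$ and $\theta^a$. Its adic graded pieces are contracted by $\sum\theta^a\partial/\partial f^a$, and its cohomology is supported on $\{f^a=0\}$. So it is acyclic.

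Call a sequence $(\mathcal M_k)$ of equivariant modules a *comodule* if it satisfies two conditions:

- each $\mathcal M_k$ is coherent in each formal degree and supported on $\operatorname{Sym}^k\mathbb A^4$;
- there are counital, coassociative maps $\mathcal M_{i+j}\to\mathcal M_i\otimes\mathcal F_j$ that become isomorphisms wherever $\sigma'$ is disjoint from $\sigma\cup\{0\}$.

Kernels and cokernels of morphisms of comodules are comodules. We claim that $\sum z^k\chi(\mathcal M_k)$ is $\langle S(WK)\rangle$ times a series regular along $t_4=1$.

Let $j$ be minimal with $\mathcal M_j\ne0$. Then $\Phi$ is nilpotent on the support of $\mathcal M_j$, since a nonzero eigenvalue could be split off. So $\chi(\mathcal M_j)$ is regular along $t_4=1$. The sequence $(\mathcal M_j\otimes\mathcal F_{k-j})_k$ is a comodule, and the coaction maps $\mathcal M$ to it, bijectively in degree $j$. The kernel and cokernel start in higher degree, and the claim follows by induction modulo powers of $z$.

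Apply the claim to $\mathcal M_k=t_4^k\mathcal F_k$ with coaction $(1\otimes\det\Phi)\,\delta$. It shows that replacing $z$ by $t_4z$ changes $\log\langle S(WK)\rangle$ by a regular series. So $t_4^k-1$ times the coefficient of $z^k$ is regular. ∎

Let $\mathcal Z(y)$ and $\kappa$ be the values at $t_4=1$ of $\langle S((1-t_4)yK)\rangle/\langle1\rangle$ and $\langle t_4^{\dim K}\rangle/\langle1\rangle$. For $W=\sum n_ww$ and $m\in\mathbb Z$ we obtain
$$\frac{\big\langle t_4^{m\dim K}S((1-t_4)WK)\big\rangle}{\langle1\rangle}\bigg|_{t_4=1}=\kappa^m\prod_w\mathcal Z(w)^{n_w}.\tag{2}$$
To see this, expand the regular series $(1-t_4)\log\langle S(\sum_i(w_i-w_i')K)\rangle$ to first order around $w'=w$. The derivative in $w'_i$ does not depend on the other pairs, because they cancel.

In the limit, $\mathcal Z(y)\to Z(\ell)$ with $\epsilon_1+\epsilon_2+\epsilon_3=0$. Also $\kappa\to1$, since by (χ3) the coefficient of $z^k$ in $\log\kappa$ is $O(\beta^{1-4k})$.

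## 4. Wall-crossing

**4.1.** For a plane partition $\pi$ put $P=\sum_{n\in\pi}t^n$ and $Q=yP$. Define
$$\begin{aligned}
\Omega(Q)&=(t_1+t_2+t_3+t_4)\operatorname{Sym}^2Q-\big(1+t_4(t_1+t_2+t_3)\big)\Lambda^2Q,\\
\Gamma_\pi&=(1-t_4)yQ+\Omega(Q)+\Omega(Q^\vee),\\
R_\pi&=y-(1-t_1-t_2-t_3)(Q+Q^\vee),\\
N_\pi&=P^\vee-(1-t_1-t_2-t_3)PP^\vee.
\end{aligned}$$
Thus $\Omega(K)$ is the character of the even variables of $\mathcal C^0_k$, minus those of its odd variables and of $\mathfrak{so}(k)$. In this section everything is expanded in $1/y$. In particular, for $w$ of positive degree in $y$,
$$S((1-t_4)wK)\quad\text{means}\quad t_4^{\dim K}S\big((1-t_4^{-1})w^{-1}K\big).\tag{3}$$

**Proposition 4.1.** *The expansion at $y=\infty$ of the rational function $\chi((\mathcal C^1_k\otimes V)^{O(k)})$ is*
$$\sum_{2|\pi|\le k}w_\pi\,S(\Gamma_\pi)\,\Big\langle V(K+Q+Q^\vee)\,S\big((1-t_4)R_\pi K\big)\Big\rangle_{k-2|\pi|}.$$
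*Here $w_\pi=\pm S((1-t_4)N_\pi)$ is regular along $t_4=1$, with value $1$ there.*

*Proof.* Let $\mathcal N$ be the common zero locus of the invariants $v^{\mathsf T}(\text{word})\,v$. We compute the Euler characteristic of the invariant local cohomology of $\mathcal C_k^1\otimes V$ along $\mathcal N$, in each degree in $y$. We shall see that it is a Laurent series in $1/y$. Local cohomology along $\mathcal N$ does not change the Koszul complex on a finite set of such invariants defining $\mathcal N$. So this series is the expansion at $\infty$ of the rational function.

On $\mathcal N$ the vector $v$ generates an isotropic subspace $Q$. Stratify $\mathcal N$ by $n=\dim Q$. Each stratum is smooth. It is induced from the stabilizer of $Q$, acting on the space of data that preserve $Q$ and have $v\in Q$ cyclic. That space is a vector bundle over its *centre*, which consists of the data that are block-diagonal for $K=Q\oplus K_0\oplus Q^\vee$.

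Local cohomology along the stratum is filtered by the symmetric powers of the normal bundle, twisted by its determinant and shifted by its rank. Sections over the vector bundle are filtered by the symmetric powers of the conormal bundle of the centre. Derived invariants of the unipotent radical contribute the exterior algebra of its dual Lie algebra.

Give $Q$ degree $1$ and $Q^\vee$ degree $-1$ in $y$, so that the centre is fixed. All these symmetric algebras are then generated in negative degree. Hence finitely many terms contribute to each power of $y$, each with coherent cohomology supported over $\operatorname{Sym}^k\mathbb A^4$. Their sum is the Euler characteristic, on the centre, of the degree zero part of the complex, tensored with $V$ and with $S$ of the part of nonzero degree of
$$\Omega(K)+(1-t_4)yK.$$
Substituting $K=K_0+Q+Q^\vee$, this part is $\Gamma_\pi+(1-t_4)R_\pi K_0$. The part of degree zero is $\Omega(K_0)+(1-t_4)N_\pi$.

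The quotient of the centre by $GL(n)$ is the product of the space of $\mathcal C^0_{k-2n}$ with the smooth variety $B_n$ of four $n\times n$ matrices and a cyclic vector. The complex on $B_n$ is the analogue of $\mathcal C_n^1$ for general matrices. It is supported on $\operatorname{Hilb}^n(\mathbb A^3)$. Localizing at the monomial ideals gives the formula, with $w_\pi$ the local $\chi$ of this complex at $\pi$.

It remains to compute $w_\pi$. On $B_n$ the equations $f=0$ cut out the smooth subvariety $\Phi=0$, whose cotangent character at $\pi$ is $N_\pi$. The dual of $\operatorname{coker}df$ has character $t_4N_\pi$. On this subvariety, $g$ is the differential of $\operatorname{tr}A_1[A_2,A_3]$.

The tangent space of $\operatorname{Hilb}^n(\mathbb A^3)$ at a monomial ideal has no weight that is a power of $t_4$ [2, Lemma 4.1]. So the Hessian pairs the weights $t_4^j$ and $t_4^{-1-j}$ of $N_\pi$ perfectly. Lemma 3.1 therefore applies on the fixed locus of $T$, and also on that of the subtorus $t_4=1$, with an isolated zero. In either case $w_\pi$ is $\pm S$ of the moving part of $(1-t_4)N_\pi$.

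For $T$, the trivial weights cancel in this character. For the subtorus, the whole character vanishes. The sign is then the parity of the number of powers of $t_4$ in $N_\pi$, which is even by the pairing. ∎

**4.2.** *Proof of Proposition 2.4.* Take $V=1$, sum over $k$, divide by $\langle1\rangle$, and set $t_4=1$. The left side becomes $\mathcal Z(y)$. On the right, $w_\pi=1$ and
$$\Gamma_\pi=(1+t_1+t_2+t_3)\sum_{n\in\pi}\big(y^2t^{2n}+y^{-2}t^{-2n}\big).$$
When $t_1t_2t_3=1$ we have $\sum t_i^{-1}-\sum t_i=\prod(1-t_i)$. So by (2) and (3) the bracket becomes
$$\kappa^{1+2|\pi|}\,\mathcal Z(y^{-1})^{-1}\prod_{n\in\pi}\prod_{I\subset\{1,2,3\}}\mathcal Z\Big(y^{-1}t^{-n}\prod_{i\in I}t_i\Big)^{-(-1)^{|I|}}.$$
Each coefficient in $z$ is now an identity of rational functions. Its limit is Proposition 2.4. ∎

## 5. The determinant

**5.1.** Take $m=2$ and $y_{1},y_2=(t_1t_2)^{1/2}y^{\pm1}$. Deform $\mathcal C^2_k$ by keeping $f$ and replacing $g$ with
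$$\big([A_2,A_3],\ [A_3,A_1],\ [A_1,A_2]+\alpha(v_1v_2^{\mathsf T}-v_2v_1^{\mathsf T});\ 2\alpha A_3v_2,\ -2\alpha A_3v_1\big).$$
This is equivariant, and $\sum f^ig_i=0$ still holds. The description (1) remains valid. For $\alpha\ne0$, both $A_3$ and $\Phi$ vanish on $K'$, and $A_1,A_2,v_1,v_2$ satisfy the ADHM equation.

The invariants $v_i^{\mathsf T}(\text{word in the }A\text{'s})\,v_j$ have nontrivial weights, so the origin is the only fixed point for every $\alpha$. By (χ2), the function
$$\Psi_k(y)=\chi\big((\mathcal C_k^2\otimes V)^{O(k)}\big)$$
may be computed with $\alpha=1$. It is symmetric under $y\mapsto1/y$.

From now on we restrict to the subtorus $t_3=t_1^{-1}$, $t_4=t_2^{-1}$. We let $V$ be the class function $\gamma\mapsto\exp\sum_{n\ge1}u_n\operatorname{tr}\gamma^n$, with formal variables $u_n$. It is multiplicative for orthogonal sums. Put
$$\tau(V)=\sum_kz^kt_4^{-\binom k2}\langle V\rangle_k,\qquad\Psi(y)=\sum_kz^kt_4^{-\binom{k+1}2}\Psi_k(y),\qquad p=\frac{(1-t_1)(1-t_2)}{(t_1t_2)^{1/2}}.$$

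**Lemma 5.1.** *The expansion of $\Psi(y)$ at $y=\infty$ is $\tau\big(V\cdot S(pK/y)\big)$.*

*Proof.* Work first on $T$. Apply Proposition 4.1 to the vector $v_1$, with $V\cdot S((1-t_4)y_2K)$ in place of $V$. This is an identity of rational functions in $y_1,y_2$. No denominator vanishes on $y_1y_2=t_1t_2$, so we may specialize.

The term of $\pi$ then contains the factor $w_\pi\,S((1-t_4)t_1t_2P)$, and its other factors are regular along our subtorus. If $(0,0,1)\in\pi$, this factor is zero because $1-t_4t_1t_2t_3=0$. Otherwise $\pi$ is an ordinary partition, and
$$N_\pi+t_1t_2P=\Theta+(t_3+t_1t_2)PP^\vee,$$
where $\Theta$ is the cotangent character of $\operatorname{Hilb}(\mathbb A^2)$ at $\pi$. The character $(1-t_4)(t_3+t_1t_2)PP^\vee$ has the form $W-W^\vee$, so it contributes only a signed monomial.

If $\pi\ne\emptyset$, then $\Theta$ contains the weight $t_2$, from a corner box, and no trivial weight. So $S((1-t_4)\Theta)$ vanishes when $t_4=t_2^{-1}$. Only $\pi=\emptyset$ survives. Now use (3) and the identity $(1-t_4)y_2+(1-t_4^{-1})y_1^{-1}=p/y$. ∎

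**5.2.** For $r,s\ge1$ put
$$y_{rs}=t_1^{-r/2}t_2^{-s/2},\qquad\tilde y_{rs}=t_1^{r/2}t_2^{-s/2},\qquad K_{rs}=\sum_{i=1}^r\sum_{j=1}^st_1^{\,i-\frac{r+1}2}\,t_2^{\,j-\frac{s+1}2}.$$
Summing geometric series gives
$$pK_{rs}=y_{rs}+y_{rs}^{-1}-\tilde y_{rs}-\tilde y_{rs}^{-1}.\tag{4}$$

**Lemma 5.2.** *The poles of $\Psi$ in $y$ are at most simple and lie among the points $\pm y_{rs}^{\pm1}$. Moreover*
$$\Big[(1-y^2t_1^rt_2^s)\,\Psi(y)\Big]_{y=y_{rs}}=\frac{(-zt_1t_2)^{rs}\,V(K_{rs})\,\Psi(\tilde y_{rs})}{\prod(1-t_1^it_2^j)},$$
*where the product runs over $-r<i\le r$ and $-s<j\le s$, with $(i,j)\ne(0,0)$.*

*Proof. Step 1: the fixed locus.* Take $\alpha=1$. On the support, the invariants involving vectors are $v_i^{\mathsf T}(\text{word in }A_1,A_2)\,v_j$. Their weights locate the poles. Replacing $y$ by $-y$ amounts to replacing $V(\gamma)$ by $V(-\gamma)$, so it suffices to study $y=y_{rs}$.

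On the subtorus $y=y_{rs}$, such an invariant has trivial weight only if $i=j=1$ and the word has bidegree $(r-1,s-1)$. Hence, at a fixed point, $v_2$ is orthogonal to $K'$ and so vanishes. Then $A_1,A_2$ commute, and $K'$ is either $0$ or $\mathbb C[x_1,x_2]/(x_1^r,x_2^s)$. All the matrices vanish on $K''$.

For $k<rs$ there is therefore no pole. For $k\ge rs$ the fixed locus is a line, with coordinate $c=v_1^{\mathsf T}A_1^{r-1}A_2^{s-1}v_1$ of weight $y^2t_1^rt_2^s$. So the pole is at most simple. By (χ2), the value we want is the local $\chi$ of the complex obtained by appending $c-1$ to $f$, taken at the point $c=1$ of this line. There $K=K'\perp K_0$, the subtorus acts on $K'$ with character $K_{rs}$, and the stabilizer is $O(K_0)$.

*Step 2: reduction to a quadratic model.* By Luna's slice theorem we may work on a linear slice $N$, with group $O(K_0)$. Write $N=N_0\oplus N_1$, where $N_0$ is the kernel of $d(f,g)$. Let $I\subset F\oplus F^\vee$ be the image of $d(f,g)$. Since $\Phi=0$ at our point, $I$ is the sum of a subspace of $F$ and a subspace of $F^\vee$.

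Consider the family $\sigma^{-2}(f,g)(\sigma n_0+\sigma^2n_1)$. Its member at $\sigma=0$ is the linear part in $n_1$ plus the quadratic part in $n_0$. The identity $\sum f^ig_i=0$ makes the quadratic part orthogonal to $I$, and a translation of $n_1$ removes its component in $I$. So this member is the product of two complexes: one on $N_1$, to which Lemma 3.1 applies, and one on $N_0$, given by the quadratic part with values in $I^\perp/I$.

Step 3 shows that the origin is an isolated fixed point at $\sigma=0$. For $\sigma\ne0$ the fibres are dilations of the original one, so no other fixed point approaches the origin as $\sigma\to0$. By (χ2) we may compute at $\sigma=0$.

*Step 3: the blocks.* Put $k'=rs$ and $k_0=k-k'$.

On the $K'$-block, the linearized equations are injective on $\delta\Phi$ and on $\delta A_3$, because $v_1$ is cyclic. For the same reason the linearized ADHM equation is surjective. These ranks add up to $k'(k'+1)+\binom{k'}2$, which is the number of odd variables in the block. So the block contributes nothing to $I^\perp/I$. It contributes to $N_0$ the tangent space of the ADHM quotient, cut by $c=1$. Before the cut, the cotangent character is
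$$(y_1+y_2)K_{rs}+(t_1+t_2)\operatorname{Sym}^2K_{rs}-(1+t_1t_2)\Lambda^2K_{rs}=\sum_{-r<i\le r}\ \sum_{-s<j\le s}t_1^it_2^j.$$
The cut removes the trivial weight. This gives the denominator in the lemma.

For the off-diagonal block, give $\mathbb W=K'\oplus K'\oplus\mathbb C^2$ its natural symplectic form, and define
$$h:K'\to\mathbb W,\qquad h(u)=(A_1u,\ A_2u,\ v_1^{\mathsf T}u,\ v_2^{\mathsf T}u).$$
The map $h$ is injective because $v_1$ is cyclic, and its image is isotropic by the ADHM equation. So $E=(\operatorname{im}h)^\perp/\operatorname{im}h$ is a symplectic plane. By (4), its coordinates have character
$$y_1+y_2-(1-t_1)(1-t_2)K_{rs}=(t_1t_2)^{1/2}(\tilde y_{rs}+\tilde y_{rs}^{-1}).$$

The off-diagonal blocks of $A_1,A_2$, together with the $K_0$-components of $v_1,v_2$, form a vector $\eta\in\mathbb W\otimes K_0$. The orbit directions are $\operatorname{im}h\otimes K_0$, and the linearized ADHM equation is the symplectic adjoint of $h$. So this block contributes $E\otimes K_0$ to $N_0$.

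The off-diagonal parts of $([\Phi,A_1],[\Phi,A_2],\Phi v_j)$ also form a vector in $\mathbb W\otimes K_0$. Up to signs, its linear part is $h$ applied to the off-diagonal block of $\Phi$, and its quadratic part on $N_0$ is $\Phi|_{K_0}\,\eta$. The same holds for the dual components of $g$, with $A_3$ in place of $\Phi$. So the block contributes two copies of $E\otimes K_0$ to $I^\perp/I$.

Finally, on the $K_0$-block there is no linear part. The quadratic part on $N_0$ consists of the commutators, with the symplectic square of $\eta$ added to $[A_1,A_2]$. Altogether we obtain the deformed complex $\mathcal C^2_{k_0}$, with $y$ replaced by $\tilde y_{rs}$. Its origin is an isolated fixed point, because $\tilde y_{rs}^{\pm2}t_1^it_2^j\ne1$ for $i,j\ge1$. The insertion $V$ contributes $V(K_{rs})V(K_0)$.

*Step 4: the twist.* On $N_1$, Lemma 3.1 gives the product of the odd variables dual to $I\cap F^\vee$. Their character is
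$$t_3t_4(\Lambda^2K'+K'K_0)+t_3^{-1}(\operatorname{Sym}^2K'+K'K_0).$$
The twist is therefore $(-1)^{k'}t_3^{-k'}t_4^{\binom k2-\binom{k_0}2}$. With the normalization of $\Psi$ it becomes $(-z/t_3t_4)^{k'}=(-zt_1t_2)^{rs}$. ∎

**5.3.** *Proof of Proposition 2.3.* Regard $\Psi$ as a function of $Y=y+1/y$. Index its poles by $\rho=(r,s,\pm)$, and put
$$Y_\rho=\pm(y_{rs}+y_{rs}^{-1}),\qquad\tilde Y_\rho=\pm(\tilde y_{rs}+\tilde y_{rs}^{-1}).$$
Let $V_\rho$ be the value of $V$ on the eigenvalues $K_{rs}$, multiplied by the sign $\pm$. Lemmas 5.1 and 5.2 give the partial fraction decomposition
$$\Psi(Y)=\tau(V)+\sum_\rho\frac{\gamma_\rho\,\Psi(\tilde Y_\rho)}{Y-Y_\rho},\qquad\gamma_\rho=c_\rho z^{rs}V_\rho.$$
The constants $c_\rho$ are given by Lemma 5.2, do not depend on $V$, and change sign with $\pm$.

Put $C_{\rho\sigma}=\gamma_\sigma/(\tilde Y_\rho-Y_\sigma)$ and $D(V)=\det(1-C)$. Evaluating at the points $\tilde Y_\rho$ gives a linear system for the values $\Psi(\tilde Y_\rho)$. Solving it, and using the formula for the determinant of a rank one perturbation, we get
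$$\frac{\Psi(Y)}{\tau(V)}=\frac1{D(V)}\det\left(\delta_{\rho\sigma}-C_{\rho\sigma}\,\frac{Y-\tilde Y_\rho}{Y-Y_\sigma}\right).$$
Conjugating by a diagonal matrix replaces $\tilde Y_\rho$ by $\tilde Y_\sigma$ in the last fraction. By (4), that fraction is then the value of $S(pK/y)$ on the eigenvalues attached to $\sigma$. So the determinant is $D(V\cdot S(pK/y))$.

By Lemma 5.1, $\tau/D$ is therefore unchanged when $V$ is multiplied by $S(pK/y)$. This operation shifts $u_n$ by $p(t_1^n,t_2^n)/(ny^n)$, and $p(t_1^n,t_2^n)\ne0$. Iterate it with arbitrarily many independent variables $y$. Since power sums are algebraically independent, $\tau/D$ does not depend on the $u_n$. Hence
$$\frac{\tau(V)}{\tau(1)}=\frac{D(V)}{D(1)}.$$

Now take $V=S((1-t_4)yK)$ and pass to the limit, with $\epsilon=(a,b,-a,-b)$. By Proposition 3.2 the left side tends to $Z(\ell)$. On the right, $\gamma_\rho=O(\beta^2)$, so the entries of $C$ that link opposite signs tend to $0$. On the block with sign $-$ we have $V_\rho\to1$, and this block cancels from the ratio. On the block with sign $+$ we have $V_\rho\to U_{rs}$, and Lemma 5.2 gives
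$$C_{(r',s'),(r,s)}\longrightarrow\frac{2(-z)^{rs}\,U_{rs}}{\Pi_{rs}\,\big[(ra+sb)^2-(r'a-s'b)^2\big]}.$$
So the ratio tends to $\Delta(U)/\Delta(1)$. ∎

## 6. Examples

**Example 6.1** (The first coefficients). The determinant gives
$$\mathcal E=\frac z\ell-\frac{z^2}{2\ell^2(\ell+b)(\ell^2-a^2)}+\cdots.$$
Expanding through order $z^4$, we find that $k$ times the coefficient of $z^k$ in $\log\sum s_kz^k$ is the following combination of Chern numbers.

| $k$ | $L^3$ | $c_1L^2$ | $c_1^2L$ | $c_2L$ | $c_1^3$ | $c_1c_2$ | $c_3$ |
|---|---|---|---|---|---|---|---|
| 1 | 1 | 0 | 0 | 0 | 0 | 0 | 0 |
| 2 | −35 | 21 | −7 | 7 | 1 | −2 | 1 |
| 3 | 1320 | −1320 | 616 | −440 | −120 | 192 | −72 |
| 4 | −51415 | 67095 | −38145 | 22365 | 8849 | −12312 | 3989 |

The row $k=2$ is the classical double point formula. The row $k=4$ is the first for which the Hilbert scheme is singular.

**Example 6.2** (Sums of powers). Take $X=\mathbb P^3$ and $L=\mathcal O(d)$. Then $\sigma_k(X)$ is the closure of the image of
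$$\mathbb P^{4k-1}\dashrightarrow\mathbb P(\operatorname{Sym}^d\mathbb C^4),\qquad(l_1,\dots,l_k)\mapsto l_1^d+\dots+l_k^d.$$
For $d\ge2k-1$ this map has degree $k!\,d^{k-1}$ onto its image. If $B$ is its base scheme and $H$ the hyperplane class, then
$$\int(1+dH)^{4k-1}\cap s(B,\mathbb P^{4k-1})=d^{4k-1}-k!\,d^{k-1}s_k.$$
So Theorem 2.1 evaluates, for all these $k$ and $d$ at once, an excess intersection of the kind computed case by case in [1]. For $k=4$ it gives
$$\begin{aligned}24\,s_4={}&d^{12}-210d^9+504d^8-420d^7+14355d^6-59880d^5+93596d^4\\&-374850d^3+1635060d^2-2865180d+1722024.\end{aligned}$$
For $d\ge3$ a general sum of four $d$-th powers has a unique decomposition, so $s_4$ is the degree of $\sigma_4$. For quartics we get $72885$. For cubics we get $105$, the degree found from explicit equations by Furukawa and Han [7]. This last check is independent of our argument and involves all seven columns of the table.

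**Example 6.3** (Products of lines). For $X=(\mathbb P^1)^3$ and $L=\mathcal O(d,d,d)$, the seven Chern numbers are $6d^3$, $12d^2$, $24d$, $12d$, $48$, $24$, $8$. For $d=1$ we get $s_2=1$: a general $2\times2\times2$ tensor is uniquely a sum of two tensors of rank one. For $d=3$ we get $s_4=11017755$.
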